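# Mirror Descent with Adaptive Blocks: Linear Dimension Dependence on Every Convex Body

Claude

*Autonomous unpublished manuscript*

**Abstract.** Block variants of stochastic mirror descent read only part of the subgradient in each iteration, and pay for this with proportionally more iterations. We determine how much derivative information is needed in total. On every convex body in $\mathbb R^n$, a nonsmooth stochastic convex program whose sample functions have oscillation at most one can be solved to accuracy $\epsilon$ with $\tilde O(n/\epsilon^2)$ directional derivatives, or with as many function values. No Lipschitz or geometric assumption is needed. The bound is optimal up to logarithmic factors on each individual body. On the cube it matches the number of full subgradients that any method needs, whereas methods with fixed coordinate blocks need $\Omega(n^2/\epsilon^2)$ partial derivatives. The algorithm draws a new block of random directions, of logarithmic expected size, in every iteration. Its analysis rests on a Bernstein inequality that we prove for general log-concave measures.

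## 1. Introduction

We study the stochastic program
$$f^*:=\min_{x\in X}\{f(x):=\mathbb E[F(x,\xi)]\},\tag{1.1}$$
where $X\subset\mathbb R^n$, $n\ge2$, is a known convex body and $f$ is convex and continuous. An $\epsilon$-solution is a random point $\bar x\in X$ with $\mathbb Ef(\bar x)-f^*\le\epsilon$.

Stochastic mirror descent [21] solves (1.1) by reading a full stochastic subgradient $G(x,\xi)$ in each iteration. For $X=X_1\times\dots\times X_b$, Dang and Lan [8] introduced the stochastic block mirror descent (SBMD) method, which reads one of the $b$ blocks. With comparable blocks, its iteration bound is $b$ times that of the full method, so the two methods read the same number of derivatives. That number depends heavily on the geometry. For normalized problems it is of order $n/\epsilon^2$ on the Euclidean ball. On the cube, with functions that are Lipschitz in the maximum norm, $n/\epsilon^2$ iterations are necessary [2], and the full method reads $n^2/\epsilon^2$ numbers.

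The same gap appears in derivative-free optimization. Random-direction methods use $\tilde O(n/\epsilon^2)$ function values in Euclidean and $\ell_1$ geometry [9, 22, 25]. For a general convex body, the best bounds known to us are at least quadratic in $n$, even for a deterministic function and constant accuracy [17, 23]. Recent lower bounds show that nearly $n^2$ values are necessary at high accuracy [12]. On the Euclidean ball, randomized methods need $\tilde\Omega(n\min\{n,\epsilon^{-2}\})$ values [27]. These results leave open whether other geometries are harder by a further factor of $n$.

Our goal is to settle this question. A *query* selects a new or previously drawn sample $\xi$ and a point $x$. It returns one real number, either a directional derivative $\langle G(x,\xi),d\rangle$ for a chosen $d$, or the value $F(x,\xi)$. We measure the scale of the problem in an affine invariant way.

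**Assumption 1.** One of the following holds for a known $V>0$ and all $x\in\operatorname{int}X$.

a) Each $F(\cdot,\xi)$ is convex, $G(x,\xi)\in\partial F(x,\xi)$, and $\omega:=\sup_XF(\cdot,\xi)-\inf_XF(\cdot,\xi)$ satisfies $\mathbb E\omega^2\le V^2$.

b) $\mathbb EG(x,\xi)\in\partial f(x)$, and $\omega:=\max_{y,z\in X}\langle G(x,\xi),y-z\rangle$ satisfies $\mathbb E\omega^2\le V^2$.

Case a) includes every continuous convex $f:X\to[0,V]$. Case b) includes the nonsmooth setting of [8] on bounded sets, with $V=\sum_iM_i\operatorname{diam}X_i$.

Our contributions are as follows. Firstly, we present a multilevel block mirror descent (MBMD) method that finds an $\epsilon$-solution with
$$O\Big(n\log^6n\cdot\frac{V^2}{\epsilon^2}\log\frac V\epsilon\Big)\tag{1.2}$$
directional derivatives, on every convex body. Under Assumption 1a), function values suffice. Combined with [17, 27], this shows that the randomized complexity of minimizing a convex function $X\to[0,1]$ from its values, in the worst case over $X$, is $\tilde\Theta(n\min\{n,\epsilon^{-2}\})$.

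Secondly, we show that (1.2) is optimal for stochastic problems on *each* convex body, up to logarithms. The total amount of derivative information therefore does not depend on the geometry. We also show that fixed coordinate blocks lose a factor of $n$ on the cube.

Thirdly, we prove a Bernstein inequality for arbitrary log-concave measures. It controls mirror steps far longer than those covered by self-concordance.

The method combines several known ideas. These are the entropic barrier [5], recovery of gradients by compressed sensing (used in [6, 26] under sparsity assumptions), and randomized multilevel debiasing [24]. A theorem of Bizeul and Klartag [4] replaces sparsity. Our results concern the number of queries, and we claim no polynomial bound on the arithmetic cost for a general body.

Section 2 presents the method and its convergence properties. Section 3 proves the Bernstein inequality, Section 4 gives the lower bounds, and Section 5 concludes.

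### 1.1. Notation and terminology

We write $|\cdot|$ for the Euclidean norm, $Z$ for a standard Gaussian vector, and $\ell:=1+\log n$. The letters $C,c$ denote positive absolute constants. Relative entropy, mutual information and the quadratic Wasserstein distance are denoted by $D(\cdot\|\cdot)$, $I(\cdot;\cdot)$ and $W_2$. For a random vector $U$, $\operatorname{Var}U:=\mathbb E|U-\mathbb EU|^2$.

All log-concave measures below are probability measures with a density and compact support. Such a measure is *isotropic* if it has mean zero and identity covariance. Put $\Lambda_\nu(\theta):=\log\int e^{\langle\theta,y\rangle}d\nu(y)$. Isotropic log-concave measures have subexponential marginals, so they satisfy
$$\Lambda_\nu(\theta)\le C|\theta|^2\quad\text{for }|\theta|\le c.\tag{1.3}$$

We use the following known results.

- **(F1)** [13] A log-concave $\mu$ on $\mathbb R^n$ satisfies the Poincaré inequality $\operatorname{Var}_\mu\phi\le P\int|\nabla\phi|^2d\mu$ with $P\le C\ell\,\|\operatorname{Cov}\mu\|_{\rm op}$.
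- **(F2)** [14] A log-concave density $q$ on $\mathbb R^m$ satisfies $\sup q\le C^m(\det\operatorname{Cov}q)^{-1/2}$.
- **(F3)** Let $Y$ be isotropic and log-concave in $\mathbb R^n$. Every convex, positively homogeneous $g:\mathbb R^n\to[0,\infty)$ satisfies $c\ell^{-1}\mathbb Eg(Z)\le\mathbb Eg(Y)\le C\ell\,\mathbb Eg(Z)$. The first inequality is from [4]. The second, which we use only for seminorms, is from [11] combined with (F1).
- **(F4)** [19] If $\bar\mu$ has Poincaré constant $P$, then $W_2^2(\mu,\bar\mu)\le4P\chi^2(\mu\|\bar\mu)$.
- **(F5)** [3, §9.4] Let $\nu$ be log-concave and let $\Psi_0,\Psi_1$ be Brenier maps with source $\nu$. Then $D\big(((1-s)\Psi_0+s\Psi_1)_\#\nu\,\|\,\nu\big)$ is convex in $s\in[0,1]$.
- **(F6)** (Low $M^*$ estimate; see [18].) If $A$ is a symmetric convex body and $\Gamma$ is an $m\times n$ standard Gaussian matrix, then $\mathbb E\max_{u\in A\cap\ker\Gamma}|u|^2\le C(\mathbb E\max_{u\in A}\langle Z,u\rangle)^2/m$.

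## 2. The MBMD method for nonsmooth convex optimization

Assumption 1 is in force throughout this section. In either case it gives $f-f^*\le V$ on $X$ and, for all $y\in X$,
$$\langle G(x,\xi),y-x\rangle\le\omega,\qquad\mathbb E\max\{\langle G(x,\xi),y-x\rangle,-\omega\}\le f(y)-f(x).\tag{2.1}$$

### 2.1. The MBMD algorithm

For a product measure, the estimate (1.3) extends to all $\theta$ with $\|\theta\|_\infty\le c$. The next theorem, proved in Section 3, provides a substitute for the maximum norm for every log-concave measure.

**Theorem 2.1.** *For every isotropic log-concave $\nu$ on $\mathbb R^n$ there is a norm $\|\cdot\|_\nu$ such that $\mathbb E\|Z\|_\nu^2\le C\ell^6$ and*
$$\Lambda_\nu(\theta)\le C\ell^2|\theta|^2\quad\text{whenever }\|\theta\|_\nu\le1.$$

**Algorithm 1 (MBMD).** Let a stepsize $\gamma>0$ be given. Set $J=\lceil\log_2n\rceil$ and $s_1=0$. For $k=1,\dots,N$:

1. Let $\nu_k$ have density proportional to $e^{-\langle s_k,x\rangle}$ on $X$, with mean $x_k$ and covariance $\Sigma_k$. Let $K$ and $\nu$ be the images of $X$ and $\nu_k$ under $x\mapsto\Sigma_k^{-1/2}(x-x_k)$. Put $h(u):=\max_{y\in K}\langle u,y\rangle$. Draw $\xi_k$, and denote by $v:=\Sigma_k^{1/2}G(x_k,\xi_k)$ the rescaled subgradient, which is not observed.

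2. Draw a level $j_k$, equal to $j\in\{1,\dots,J\}$ with probability $2^{-j}$ and to $0$ otherwise. Draw independent standard Gaussian vectors $z_i,z_i'$, $i\le2^J$. If $j_k\ge1$, query $\langle z_i,v\rangle$ and $\langle z_i',v\rangle$ for $i\le2^{j_k}$.

3. Compute the following estimates $v_j$ for $j\le j_k$. Set $v_0=0$ and $v_J=v$; at level $J$ the answers determine $v$. For $0<j<J$ and $m=2^j$, let
$$a_j\in\operatorname{argmin}\{h(u):\langle z_i,u\rangle=\langle z_i,v\rangle,\ i\le m\},\qquad y_j=a_j+\frac1m\sum_{i\le m}\langle z_i',v-a_j\rangle z_i',$$
and let $v_j$ minimize
$$R_j(u):=\max\big\{h(u),\ \ell^{-1}\sqrt m\,|u-a_j|,\ \ell^{-4}m\,\|u-y_j\|_\nu\big\}.$$

4. If $j_k\ge1$ and
$$\gamma2^j\|v_j-v_{j-1}\|_\nu\le1\tag{2.2}$$
holds for all $1\le j\le j_k$, set $\tilde v=2^{j_k}(v_{j_k}-v_{j_k-1})$. Otherwise set $\tilde v=0$. Update $s_{k+1}=s_k+\gamma\Sigma_k^{-1/2}\tilde v$.

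**Output:** $\bar x_N=N^{-1}\sum_{k=1}^Nx_k$.

Three remarks are in order. Firstly, this is mirror descent with the entropic barrier of $X$ as the distance generating function. All selections are taken measurable.

Secondly, $\langle z_i,v\rangle$ is the directional derivative along $\Sigma_k^{1/2}z_i$. An iteration makes $2J$ queries in expectation, and its directions are chosen before any of its answers is seen.

Thirdly, if $X$ is a box, then $\nu_k$ is a product measure and one may take $\|\cdot\|_\nu=C\|\cdot\|_\infty$. Step 1 is then in closed form, and Step 3 consists of linear and second-order cone programs.

### 2.2. Convergence properties of MBMD

For the analysis, we regard all of $v_0,\dots,v_J$ as defined, independently of $j_k$.

**Lemma 2.2.** *Fix $s_k$ and $\xi_k$. There are random variables $\Omega_0,\dots,\Omega_J$ with $\mathbb E\Omega_j^2\le Ch(v)^2$ such that*
$$h(v_j)\le\Omega_j,\qquad|v_j-v|\le2\ell\,2^{-j/2}\Omega_j,\qquad\|v_j-v\|_\nu\le2\ell^4\,2^{-j}\Omega_j.\tag{2.3}$$

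*Proof.* Let $K^\circ=\{h\le1\}$. The function $g(y)=\max_{u\in K^\circ}\langle y,u\rangle$ is at most $1$ on $K$, the support of $\nu$. Hence (F3) gives
$$\mathbb E\max_{u\in K^\circ}\langle Z,u\rangle\le C\ell.\tag{2.4}$$
Since $0\in K^\circ$, this implies $|u|\le C\ell\,h(u)$ for all $u$.

By Jensen's inequality, $\mathbb E\|PZ\|_\nu^2\le C\ell^6$ for every orthogonal projection $P$. In particular, $\|u\|_\nu\le C\ell^3|u|$. So we may take $\Omega_0=Ch(v)$ and $\Omega_J=h(v)$.

For $0<j<J$, put $\Omega_j=R_j(v)$. Then (2.3) follows from $R_j(v_j)\le R_j(v)$ and the triangle inequality. It remains to bound $\mathbb E\Omega_j^2$.

Let $r=v-a_j$. Since $h(a_j)\le h(v)$, we have $r\in h(v)(K^\circ-K^\circ)$. Also, $r$ is orthogonal to $z_1,\dots,z_m$. By (F6) and (2.4),
$$\mathbb E|r|^2\le C\ell^2h(v)^2/m.$$
If $r=0$ then $y_j=v$. Otherwise condition on $r$ and write $z_i'=t_i\,r/|r|+z_i^\perp$, with independent Gaussian components. Then
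$$y_j-v=\Big(\frac1m\sum_{i\le m}t_i^2-1\Big)r+\frac{|r|}m\sum_{i\le m}t_iz_i^\perp .$$
Each term has mean square $\nu$-norm at most $C\ell^6|r|^2/m$. Therefore $\mathbb E\|y_j-v\|_\nu^2\le C\ell^8h(v)^2/m^2$. These two estimates give $\mathbb ER_j(v)^2\le Ch(v)^2$. ∎

**Theorem 2.3.** *For all $\gamma>0$, $\delta\in(0,1)$ and $N\ge1$,*
$$\mathbb Ef(\bar x_N)-f^*\le\delta V+\frac{n\log(1/\delta)}{\gamma N}+C\gamma\ell^5V^2.\tag{2.5}$$

*Proof.* Let $x^*$ be optimal and put $x_\delta=(1-\delta)x^*+\delta x_1$. Then $f(x_\delta)\le f^*+\delta V$. Define
$$P_k:=n\log\frac1\delta+\log\Big(\frac1{\operatorname{vol}X}\int_Xe^{-\langle s_k,x-x_\delta\rangle}dx\Big).$$
The subset $(1-\delta)x^*+\delta X$ of $X$ has relative volume $\delta^n$ and centroid $x_\delta$. Jensen's inequality on this subset shows that $P_k\ge0$.

With $y=\Sigma_k^{-1/2}(x_\delta-x_k)\in K$, we have
$$P_{k+1}-P_k=\Lambda_\nu(-\gamma\tilde v)+\gamma\langle\tilde v,y\rangle.\tag{2.6}$$
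We bound the expectations of the two terms, conditionally on the earlier iterations. Put $\Omega^2=\omega^2+\sum_j\Omega_j^2$. Since $h(v)\le\omega$ by (2.1), Lemma 2.2 gives $\mathbb E\Omega^2\le C\ell V^2$.

Step 4 ensures $\|\gamma\tilde v\|_\nu\le1$. Theorem 2.1 and (2.3) therefore give
$$\mathbb E\Lambda_\nu(-\gamma\tilde v)\le C\ell^2\gamma^2\sum_{j=1}^J2^j\,\mathbb E|v_j-v_{j-1}|^2\le C\gamma^2\ell^4\,\mathbb E\Omega^2\le C\gamma^2\ell^5V^2.$$

Next, let $j^*\in\{0,\dots,J\}$ be the largest index such that (2.2) holds for all $1\le j\le j^*$. Averaging $\tilde v$ over $j_k$ gives a telescoping sum equal to $v_{j^*}$.

If $j^*=J$, this vector is $v$. If $j^*<J$, then (2.3) and the failure of (2.2) imply $C\gamma\ell^4\Omega\ge1$, while $\langle v_{j^*},y\rangle\le h(v_{j^*})\le\Omega$. In both cases,
$$\langle v_{j^*},y\rangle\le\max\{\langle v,y\rangle,-\omega\}+C\gamma\ell^4\Omega^2.$$
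As $\langle v,y\rangle=\langle G(x_k,\xi_k),x_\delta-x_k\rangle$, relation (2.1) yields
$$\mathbb E\langle\tilde v,y\rangle\le f(x_\delta)-f(x_k)+C\gamma\ell^5V^2.$$

Insert both bounds in (2.6) and sum over $k$. The result follows from $P_1=n\log(1/\delta)$, $P_{N+1}\ge0$ and the convexity of $f$. ∎

We now specify the parameters.

**Corollary 2.4.** *For $0<\epsilon\le V/2$, an $\epsilon$-solution can be found with at most $Cn\ell^6(V/\epsilon)^2\log(V/\epsilon)$ directional derivatives.*

*Proof.* Take $\delta=\epsilon/(4V)$, $\gamma=c\epsilon/(\ell^5V^2)$ and $N=\lceil4n\log(1/\delta)/(\gamma\epsilon)\rceil$. For small $c$, the right side of (2.5) is at most $3\epsilon/4$.

The query counts of the iterations are independent, with mean $2J$ and variance at most $Cn$. Stop and return $x_1$ if their total would exceed $4JN$. By Chebyshev's inequality, this has probability at most $Cn/N\le\epsilon/(4V)$. It adds at most $\epsilon/4$ to the expected error. ∎

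On the Euclidean ball, this recovers the known rate up to logarithms. On the cube, with $\|G\|_1\le1$, the total number of scalar queries is within logarithmic factors of the lower bound on the number of full subgradients [2]. In that case the factor $b$ of the SBMD method disappears.

### 2.3. The MBMD method with function values

**Corollary 2.5.** *Under Assumption 1a), Corollary 2.4 also holds with function values in place of directional derivatives.*

*Proof.* Fix a ball of center $x_0$ and radius $3\rho$ inside $X$. Let $\zeta$ be uniform on the concentric ball of radius $\rho$, and let $\delta=\epsilon/(3V)$. Consider the sample functions
$$F'(x;\xi,\zeta,Z)=F((1-\delta)x+\delta\zeta,\xi)+\tau\langle Z,x\rangle .$$
Choose $\tau>0$, depending only on $X$ and $V$, so that they satisfy Assumption 1a) with $2V$. Their mean $f'$ satisfies $\min f'\le f^*+\epsilon/3$ and $f((1-\delta)x+\delta x_0)\le f'(x)$. Thus an $\epsilon/3$-solution for $f'$ yields a $2\epsilon/3$-solution for $f$.

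We simulate Corollary 2.4 for $F'$. In each iteration it suffices to query an orthonormal basis of the span of the required directions. Put $z=(1-\delta)x_k+\delta\zeta$, and suppress $\xi$. Almost surely, $F$ is differentiable at $z$. For each basis vector $d$, replace $\langle\nabla F(z),d\rangle$ by $(F(z+td)-F(z))/t$, where $0<t\le\delta\rho$. This at most doubles the number of queries.

By convexity, the error $e_d$ satisfies
$$0\le e_d\le\langle\nabla F(z+td)-\nabla F(z),d\rangle.$$
Both gradients have norm at most $\omega/(\delta\rho)$. Hence $\mathbb Ee_d\le2V\beta(t)/(\delta\rho)$, where $\beta(t)$ is the total variation distance between the laws of $\delta\zeta$ and $\delta\zeta+td$. This distance does not depend on $F$, $x_k$ or $d$, and it tends to zero with $t$.

The answers carry independent $N(0,\tau^2)$ noise. So the errors change their joint law by at most $\sum_d\mathbb Ee_d/\tau$ in total variation. Choose $t$ so that the sum over all iterations is at most $\epsilon/(3V)$. The simulation then adds at most $\epsilon/3$ to the expected error. ∎

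## 3. A Bernstein inequality for log-concave measures

In this section we prove Theorem 2.1. Let $\nu'$ be the law of $(Y-Y')/\sqrt2$ for independent $Y,Y'\sim\nu$. It is isotropic and log-concave, and $\Lambda_\nu(\theta)\le\Lambda_{\nu'}(\sqrt2\theta)$. So we may assume that $\nu$ is symmetric.

Let $\Lambda^*$ be the convex conjugate of $\Lambda=\Lambda_\nu$, and put
$$B_p:=\{x:\Lambda^*(x)\le p\},\qquad p\ge1.$$
These sets are convex and symmetric, and they lie in the interior of the support of $\nu$. By (1.3), convexity and $\Lambda^*(0)=0$,
$$|x|\le Cp\ \text{ on }B_p,\qquad(p'/p)B_p\subset B_{p'}\ \text{ for }p'\le p.\tag{3.1}$$

The main task is to cover $B_p$ by few Euclidean balls of radius about $\sqrt p$. We first show that the mean of $\nu$ can be moved to $x$ at an entropy cost of order $p$ and a transport cost of order $|x|+\sqrt p$, up to a logarithm. We then use the moved measures as a communication channel. Transport inequalities modulo translations appear in [7], and the reduction of covariance by a Gaussian observation follows [10].

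### 3.1. Moving the mean

Define
$$H(x,\Sigma):=\inf\{D(\mu\|\nu):\mu\text{ has mean }x,\ \operatorname{Cov}\mu\preceq\Sigma\}.$$
This function is jointly convex. Indeed, along the interpolation in (F5) the mean is affine, while the relative entropy and the variance in each direction are convex.

**Lemma 3.1.** *There is an absolute constant $\kappa\ge2$ such that $H(x,\kappa I)\le5p$ for all $x\in B_p$.*

*Proof.* Let $\mu$ be the exponential tilt of $\nu$ with mean $x$. It is log-concave, and $D(\mu\|\nu)=\Lambda^*(x)\le p$. Let $E$ be spanned by the eigenvectors of $\operatorname{Cov}\mu$ with eigenvalue above $\kappa$. We may assume $m=\dim E\ge1$. Let $\Sigma_E$ be the restriction of $\operatorname{Cov}\mu$ to $E$.

Let $q$ and $e^{-\varphi}$ be the marginal densities of $\mu$ and $\nu$ on $E$, and write $\operatorname{ent}q=-\int q\log q$. Convexity gives $\varphi(y)/2\ge\varphi(y/2)-\varphi(0)/2$, so $\int e^{-\varphi/2}\le2^me^{\varphi(0)/2}$. By Jensen's inequality and isotropy, $\varphi(0)\le\operatorname{ent}(e^{-\varphi})\le Cm$. The Gibbs inequality now yields
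$$2\operatorname{ent}q\le\int q\varphi+2\log\int e^{-\varphi/2}\le(\operatorname{ent}q+p)+Cm.$$
Since $\operatorname{ent}q\ge-\log\sup q$, (F2) gives $\frac12\log\det\Sigma_E\le p+C_1m$ with an absolute constant $C_1$. Choose $\kappa$ with $\log\kappa\ge4C_1$. Then $C_1m\le\frac14\log\det\Sigma_E$, and so $\log\det\Sigma_E\le4p$.

Let $Y\sim\mu$ and observe $W=P_E(Y+Z)$, where $P_E$ is the projection onto $E$. Then
$$I(Y;W)\le\tfrac12\log\det(I+\Sigma_E)\le4p.$$
The conditional laws $\mu_W$ of $Y$ therefore satisfy
$$\mathbb ED(\mu_W\|\nu)=D(\mu\|\nu)+I(Y;W)\le5p.$$
Their means average to $x$. The estimator $W+P_{E^\perp}x$ of $Y$ has error covariance at most $\kappa I$, so $\mathbb E\operatorname{Cov}\mu_W\preceq\kappa I$. Jensen's inequality for $H$ completes the proof. ∎

From now on we write $H(x)=H(x,\kappa I)$.

**Lemma 3.2.** *If $2x\in B_p$, there is a measure $\mu_x$ with mean $x$ such that*
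$$D(\mu_x\|\nu)\le5p,\qquad W_2^2(\mu_x,\nu)\le C\ell\,(p+|x|^2).$$

*Proof.* For $a\in B_p$, minimize
$$\log\int e^{\langle\theta,y-a\rangle-\langle Q(y-a),y-a\rangle}d\nu(y)+\kappa\operatorname{tr}Q$$
over $\theta\in\mathbb R^n$ and $Q\succeq0$. Restricting the integral to a small ball around $a$ shows that this function is coercive, so a minimizer exists. Let $\mu_a$ be the corresponding normalized measure. It is log-concave. By the optimality conditions, it has mean $a$, and
$$\operatorname{Cov}\mu_a\preceq\kappa I,\qquad(\kappa I-\operatorname{Cov}\mu_a)Q=0.$$

Along an eigenvector of $Q$ with eigenvalue $\lambda>0$, the variance of $\mu_a$ thus equals $\kappa$. The marginal in that direction is $2\lambda$-strongly log-concave, so $\kappa\le1/(2\lambda)$. In particular, $Q\preceq I/2$.

For any $\mu$ with mean $a+d$ and covariance at most $\kappa I$, integrating $\log(d\mu_a/d\nu)$ against $\mu$ gives
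$$D(\mu\|\mu_a)\le D(\mu\|\nu)-D(\mu_a\|\nu)-\langle\theta,d\rangle+|d|^2/2.$$
The case $d=0$ shows that $D(\mu_a\|\nu)=H(a)$. Hence $\mu_0=\nu$, and the first claim follows from Lemma 3.1. Adding the cases $\mu=\mu_{a+d}$ and $\mu=\mu_{a-d}$ gives
$$D(\mu_{a+d}\|\mu_a)\le H(a+d)-2H(a)+H(a-d)+|d|^2.$$

Take $d=x/M$, and put $D_i=D(\mu_{(i+1)d}\|\mu_{id})$ for $0\le i<M$. The second differences telescope. Since $H$ is convex and nonnegative with $H(0)=0$,
$$\sum_iD_i\le H(x)-H(x-d)+H(-d)+\frac{|x|^2}M\le\frac{H(2x)+H(-x)+|x|^2}M\le\frac{10p+|x|^2}M.\tag{3.2}$$
Choose $M$ so large that the right side is at most $1/2$.

Let $\mu=\mu_{id}$, $\mu'=\mu_{(i+1)d}$ and $\bar\mu=(\mu+\mu')/2$. In terms of densities,
$$\chi^2(\mu\|\bar\mu)=\chi^2(\mu'\|\bar\mu)\le\int(\sqrt\mu-\sqrt{\mu'})^2\le D_i\le\tfrac12.$$
By the Cauchy–Schwarz inequality, every test function $\phi$ then satisfies
$$\operatorname{Var}_{\bar\mu}\phi-\tfrac12(\operatorname{Var}_\mu\phi+\operatorname{Var}_{\mu'}\phi)=(\mathbb E_\mu\phi-\mathbb E_{\bar\mu}\phi)^2\le\tfrac12\operatorname{Var}_{\bar\mu}\phi.$$
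Applying (F1) to $\mu$ and $\mu'$ shows that $\bar\mu$ has Poincaré constant at most $C\ell$. By (F4) and the triangle inequality, $W_2(\mu,\mu')\le C\sqrt{\ell D_i}$. Therefore $W_2^2(\mu_x,\nu)\le C\ell M\sum_iD_i$, and (3.2) finishes the proof. ∎

### 3.2. Covering the sets $B_p$

**Lemma 3.3.** *Let $U$ take finitely many values in $B_p$. There is a random vector $Y$ with $I(U;Y)\le5p$ and*
$$\mathbb E\operatorname{Var}(U\mid Y)\le(1-\beta)\operatorname{Var}U+\beta\,C\ell^2p,\qquad\beta=c/\ell.$$

*Proof.* Put $x=(U-\mathbb EU)/4$ and $r^2=\mathbb E|x|^2$. Then $2x\in B_p$. Given $U$, draw $Y$ from $\mu_x$. By Lemma 3.2,
$$I(U;Y)\le\mathbb ED(\mu_x\|\nu)\le5p,\qquad W_2^2(\operatorname{law}Y,\nu)\le C\ell(p+r^2).$$
Couple $Y$ optimally with $Y_0\sim\nu$, taking $Y_0$ conditionally independent of $U$ given $Y$. Then $I(U;Y_0)\le5p$, and
$$r^2=\mathbb E\langle x,Y\rangle=\mathbb E\langle x,Y_0\rangle+\mathbb E\big\langle\mathbb E[x\mid Y],\,Y-Y_0\big\rangle.\tag{3.3}$$

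To bound the first term, let $L=C_2\ell$ with a large absolute constant $C_2$, and let $\lambda=1/(2L)$. Consider the convex function
$$\Phi(y)=\log\mathbb E\exp\big(\lambda\langle x,y\rangle-\lambda^2|x|^2/2\big).$$
We have $\mathbb Ee^{\Phi(Z)}=1$. So the symmetric convex set $S=\{y:\Phi(\pm y)\le\log8\}$ has Gaussian measure at least $3/4$. By Borell's lemma, its gauge has Gaussian mean at most $C$. By (F3) and Markov's inequality, $Y_0/L\in S$ with probability at least $1/2$.

Thus $\Phi(Y_0/L)$ has a median at most $\log8$. By (3.1), the map $y\mapsto\Phi(y/L)$ is $Cp/L^2$-Lipschitz. Hence (F1) gives $\mathbb E\Phi(Y_0/L)\le Cp$. The variational formula for relative entropy now yields
$$\frac\lambda L\,\mathbb E\langle x,Y_0\rangle-\frac{\lambda^2r^2}2\le I(U;Y_0)+\mathbb E\Phi(Y_0/L)\le Cp.$$
In other words, $\mathbb E\langle x,Y_0\rangle\le r^2/4+C_3\ell^2p$ for an absolute constant $C_3\ge1$.

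If $r^2\le4C_3\ell^2p$, the claim holds because conditioning does not increase the expected variance. Otherwise, (3.3) and the Cauchy–Schwarz inequality give
$$r^2/2\le\big(\mathbb E|\mathbb E[x\mid Y]|^2\big)^{1/2}\,C\sqrt\ell\,r.$$
Hence $\mathbb E|\mathbb E[x\mid Y]|^2\ge cr^2/\ell$, and the claim follows from the law of total variance. ∎

**Proposition 3.4.** *The set $B_p$ can be covered by $\exp(Cp\,\ell\log(2p))$ Euclidean balls of radius $C\ell\sqrt p$.*

*Proof.* Let $\mathcal N$ be a maximal $C_4\ell\sqrt p$-separated subset of $B_p$, and let $U$ be uniform on $\mathcal N$. By (3.1), $\operatorname{Var}U\le Cp^2$.

Apply Lemma 3.3 a total of $t=\lceil C\ell\log(2p)\rceil$ times, each time to the conditional law of $U$ given the previous observations. The expected conditional variance is then at most $C\ell^2p$, with a constant independent of $C_4$. By the chain rule, the observations carry at most $5pt$ nats of information about $U$.

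For large $C_4$, the point of $\mathcal N$ nearest to the conditional mean equals $U$ with probability at least $1/2$. Fano's inequality gives $\frac12\log|\mathcal N|\le5pt+\log2$. By maximality, the balls of radius $C_4\ell\sqrt p$ around $\mathcal N$ cover $B_p$. ∎

Proposition 3.4 is a Sudakov-type estimate of the kind conjectured, without logarithmic factors, in [16, 20]. We now deduce the Bernstein inequality by chaining.

*Proof of Theorem 2.1.* Let $\rho=C\ell$ and $J=\lceil\log_2n\rceil$. For $0\le j\le J$, choose a $\rho2^{j/2}$-net $\mathcal N_j$ of $B_{2^j}$ with $\log|\mathcal N_j|\le C\ell^22^j$. By (3.1), we may take $\mathcal N_0=\{0\}$.

Let $A_j$ consist of those vectors $2^{-j}y-2^{1-j}y'$, with $y\in\mathcal N_j$ and $y'\in\mathcal N_{j-1}$, whose length is at most $3\rho2^{-j/2}$. Define
$$\|\theta\|_\nu:=\frac{2\rho}{\sqrt n}|\theta|+2\sum_{j=1}^J\max_{a\in A_j}|\langle a,\theta\rangle|.$$
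At $\theta=Z$, each maximum has $L_2$ norm at most $C\rho2^{-j/2}\sqrt{\log(2|A_j|)}\le C\ell^2$. Hence $\mathbb E\|Z\|_\nu^2\le C\ell^6$.

Now let $\|\theta\|_\nu\le1$. By (1.3), we may assume $|\theta|\ge c$. Let $p=2^i$ be the least power of two with $p\ge\max\{1,4\rho^2|\theta|^2\}$. Then $i\le J$ and $p\le C\ell^2|\theta|^2$.

Let $x\in B_p$. For each $j\le i$, relation (3.1) provides $y_j\in\mathcal N_j$ with $|x/p-2^{-j}y_j|\le\rho2^{-j/2}$. The differences $2^{-j}y_j-2^{1-j}y_{j-1}$ belong to $A_j$. Telescoping gives
$$\langle\theta,x\rangle\le p\sum_{j=1}^i\max_{a\in A_j}|\langle a,\theta\rangle|+\rho\sqrt p\,|\theta|\le p.$$
If instead $p<\Lambda^*(x)<\infty$, apply this bound to $px/\Lambda^*(x)\in B_p$ to get $\langle\theta,x\rangle\le\Lambda^*(x)$. Therefore
$$\Lambda(\theta)=\sup_x\{\langle\theta,x\rangle-\Lambda^*(x)\}\le p\le C\ell^2|\theta|^2.\qquad∎$$

## 4. Lower complexity bounds

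We first show that no convex body admits a substantially better bound than (1.2).

**Theorem 4.1.** *Let $X$ be any convex body. For every randomized method that makes at most $T$ queries, of either kind, there is a problem satisfying Assumption 1a) and 1b) for which*
$$\mathbb Ef(\bar x)-f^*\ge c\,\ell^{-4}V\min\{1,\sqrt{n/T}\}.$$
*In particular, accuracy $\epsilon<cV/\ell^4$ requires $T\ge c^2n\ell^{-8}(V/\epsilon)^2$.*

*Proof.* After an affine change of variables, the uniform measure $\nu$ on $X$ is isotropic. Let $w(u)=\max_{y,z\in X}\langle u,y-z\rangle$ and $W^2=\mathbb Ew(Z)^2$.

We need a weak form of the mean width bound of [15], which also follows from Theorem 2.1. Jensen's inequality on $(y+X)/2$ gives $\Lambda_\nu(u)\ge\frac12\langle u,y\rangle-n\log2$ for $y\in X$. Apply Theorem 2.1 to $u=\pm Z/s$, where $s=\|Z\|_\nu+\ell|Z|/\sqrt n$. This gives $w(Z)\le Cns$, and so $W\le Cn\ell^3$.

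By (F3), there is $\tau=c/\ell$ with $\operatorname{Prob}\{\tau Z\in X\}\ge0.9$. Put $A=\{u:w(u)\le10W\}$ and $\Theta=A\cap\tau^{-1}X$. Then $\operatorname{Prob}\{Z\in\Theta\}\ge0.89$. Define
$$\phi(x)=\max_{u\in A}\Big\{\langle u,x\rangle-\frac\tau2|u|^2\Big\},$$
and denote the maximizer by $u(x)$. With $\alpha=\min\{1,\sqrt{n/T}\}$ and $\xi$ standard Gaussian, let
$$F_\theta(x,\xi)=\frac V{21W}\big[\alpha\phi(x)+\langle\xi-\alpha\theta,x\rangle\big].$$

For $\theta\in\Theta$, we have $\omega\le V(20W+w(\xi))/(21W)$ in both parts of Assumption 1, so both parts hold. Strong concavity in $u$ gives
$$\phi(x)-\langle\theta,x\rangle+\frac\tau2|\theta|^2\ge\frac\tau2|\theta-u(x)|^2.$$
The left side vanishes at $x=\tau\theta\in X$. Hence
$$f_\theta(x)-f_\theta^*\ge\frac{V\alpha\tau}{42W}|\theta-u(x)|^2.\tag{4.1}$$

Now draw $\theta$ from the standard Gaussian law. Since $\phi$ is known, a query reveals one linear functional of $\xi-\alpha\theta$. Orthonormalize the functionals applied to each sample. Each informative query then returns $-\alpha\langle d,\theta\rangle$, for a unit vector $d$, plus fresh $N(0,1)$ noise.

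The posterior of $\theta$ is therefore Gaussian with precision matrix $I+\alpha^2\sum dd^{\mathsf T}$, whose trace is at most $2n$. At least $n/2$ of its eigenvalues are at most $4$. By Anderson's inequality, $|\theta-u(\bar x)|^2\ge cn$ with probability at least $1/2$.

This event and $\{\theta\in\Theta\}$ occur together with probability above $1/3$. By (4.1), some $\theta\in\Theta$ has expected error at least $cV\alpha\tau n/W\ge cV\alpha/\ell^4$. ∎

The next result shows that the MBMD method must leave the original coordinates. It allows any number of queries per sample. Related bounds for oracles that reveal one coordinate per sample appear in [1].

**Proposition 4.2.** *Let $X=[-1,1]^n$. Every randomized method that uses only partial derivatives, at most $T$ of them, has worst-case expected error at least $cV\min\{1,n/\sqrt T\}$ under Assumption 1.*

*Proof.* Fix $\sigma\in\{\pm1\}^n$ and $0<\alpha\le1/2$. Let $\xi=(i,s)$, where $i$ is uniform on $\{1,\dots,n\}$ and $s\in\{\pm1\}$ has conditional mean $\alpha\sigma_i$. Put $F(x,\xi)=Vs\,x^{(i)}/2$. Then $\omega=V$, and
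$$f(x)-f^*\ge\frac{V\alpha}{2n}\,\#\{i:\sigma_ix^{(i)}\ge0\}.$$

Call the first nonzero answer on a sample a *hit*. If fewer than $n/2$ coordinates of a sample have been queried, the next query is a hit with probability at most $2/n$. At most $2T/n$ samples receive $n/2$ or more queries. So the expected number of hits is at most $4T/n$.

Only a hit in coordinate $i$ carries information about $\sigma_i$. By the chain rule, the relative entropy between the transcripts under $\sigma$ and under $\sigma$ with its $i$-th sign flipped, averaged over $i$, is at most $C\alpha^2T/n^2$.

Take $\alpha=c\min\{1,n/\sqrt T\}$. By Pinsker's inequality, for uniformly random $\sigma$, the expected number of indices with $\sigma_i\bar x^{(i)}\ge0$ is at least $n/4$. ∎

## 5. Conclusions

We have shown that nonsmooth stochastic convex optimization takes $\tilde\Theta(nV^2/\epsilon^2)$ scalar queries on every convex body, whether the queries are directional derivatives or function values. Mirror descent attains this bound when its blocks are drawn afresh in each iteration, with random sizes, and are decoded using the geometry of the feasible set. Fixed coordinate blocks can be worse by a factor of $n$.

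Two questions remain open. Our logarithmic factors are not optimized, and we do not know which of them are necessary. Also, the norm in Theorem 2.1 is built from exponentially large nets, and we do not know how to attain (1.2) in polynomial time on a general body.
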